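\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\shC}{\mathcal{C}}
\newcommand{\shE}{\mathcal{E}}
\newcommand{\shF}{\mathcal{F}}
\newcommand{\shH}{\mathcal{H}}
\newcommand{\shI}{\mathcal{I}}
\newcommand{\shV}{\mathcal{V}}
\newcommand{\shY}{\mathcal{Y}}
\newcommand{\shZ}{\mathcal{Z}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\GL}{\operatorname{GL}}
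\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title[Noether--Lefschetz and N\'eron specialization]
{The Noether--Lefschetz Theorem and N\'eron specialization over the
algebraic closure of a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two specialization theorems over $\overline{\FF}_p$, the one
algebraically closed field over which the known results of this kind
do not apply. Every smooth projective threefold contains, in every large degree,
surfaces with at most one node that have the same Picard group as the threefold.
Under a parity condition, which holds for all nonisotrivial elliptic curves,
an abelian scheme over a base of dimension at least two has the same
Mordell--Weil group as its restriction to each curve in a dense set.
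No case of the Tate Conjecture is assumed.
It follows that the conclusion of the strong Franchetta Conjecture holds on a
dense set of curves in $M_{g,n}$ over every field of positive
characteristic. For these fields, this answers a question of Schr\"oer.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $M_{g,n}$ be the moduli space of smooth $n$-pointed curves of genus
$g\geq 3$. The \emph{strong Franchetta Conjecture} says that the rational
points on the Picard scheme of the generic curve form the free abelian group on
the canonical class and the marked points. Over $\CC$ it goes back to the work of
Harer \cite{Harer}, Arbarello and Cornalba \cite{AC}, and Mestrano
\cite{Mestrano}. Schr\"oer \cite{Schroeer} proved it over all fields.
He also studied how small a subvariety of $M_{g,n}$ can be if its
generic point is to have the same property. Over uncountable algebraically closed
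fields he found a dense set of subvarieties of dimension at most two for which
the property holds up to torsion. He asked which denominators are needed, and
whether curves suffice. For the second question he expected that
\emph{Hilbert's Irreducibility Theorem} would have to be improved over prime
fields.

Behind these questions lies a general problem, namely to specialize a variety
without creating new divisors or new rational points. The model result is the
\emph{Noether--Lefschetz Theorem}, by which a very general surface of large
degree in a complex threefold has the same Picard group as the threefold.
Graber and Starr \cite{GS} proved an analogue for the sections of an abelian
scheme and very general curves in its base. Over countable fields one has
the specialization theorems for N\'eron--Severi groups of Andr\'e \cite{Andre},
Ambrosi \cite{Ambrosi} and Christensen \cite{Christensen}. With their help,
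Ji \cite{Ji} proved the Noether--Lefschetz Theorem, up to torsion, over every
algebraically closed field except $\overline{\FF}_p$, and Keller \cite{Keller}
obtained a result on Mordell--Weil ranks over infinite finitely generated fields.

The field $\overline{\FF}_p$ is excluded for good reasons. It has no Hilbertian
subfield, so no closed point is Galois generic. Moreover, the usual statements
are false over it. The Tate Conjecture predicts that the Picard number has the
parity of the second Betti number, and indeed the Noether--Lefschetz Theorem
fails for smooth quartic surfaces (compare \cite{Ji}, Introduction).

The first goal of this paper is to show that this parity is the only
obstruction, and that a single node removes it. Let $X$ be a smooth projective
threefold over $\overline{\FF}_p$. We prove that \emph{in every large degree
there are surfaces $Y\subset X$, smooth except for at most one ordinary double
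point, such that $\Pic(X)\ra\Pic(Y)$ is bijective} (Theorem \ref{NL}).
The node occurs exactly when the Tate Conjecture rules out a smooth example.

The second goal is the corresponding result for Mordell--Weil groups.
Let $A$ be an abelian scheme over a variety $S$ of dimension at least two over
$k=\overline{\FF}_p$. Under a parity condition, we prove that \emph{the curves
$Z\subset S$ for which N\'eron's specialization map $A(k(S))\ra A(k(Z))$ is
bijective are dense} (Theorem \ref{Neron}). The condition holds if the monodromy
is irreducible and $A$ has a degeneration of odd toric rank. In particular, it
holds for every nonisotrivial elliptic curve. Here a tangency with the
degeneration locus takes over the role of the node.

We give two applications of the method. An elliptic surface over $F=k(C)$,
with $p\geq 5$, whose $j$-invariant has a separable pole has infinitely many
$F$-rational fibers with exactly the generic Mordell--Weil group
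(Theorem \ref{elliptic}). This complements the examples of Conrad, Conrad and
Helfgott \cite{CCH}, in which the rank is expected to jump on every fiber.
Furthermore, \emph{over every field of characteristic $p>0$, the conclusion of the
strong Franchetta Conjecture holds, without denominators, on a dense set of
curves in $M_{g,n}$} (Theorem \ref{Franchetta}).

The proofs replace Hilbert's Theorem by Chebotarev's. We look for closed points
at which no Frobenius eigenvalue on the variable cohomology is a root of unity.
The monodromy groups are determined by Katz's method of moments
\cite{Katz 2004}, \cite{Katz 2005}, together with a theorem of Guralnick and Tiep
\cite{GT}. That large monodromy forces small analytic rank is well known
from the work of Deligne and Katz, for instance for surfaces in $\PP^3$ and for
twists and pullbacks of a fixed elliptic curve. We need three further steps.
We correct the parity by a local condition on the linear system.
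We pass from cohomology classes to divisors and points without the Tate
Conjecture, by adapting Ambrosi's use of a theorem of Morrow \cite{Morrow} to
points that are not Galois generic. Finally, we remove the torsion from the
cokernel. The method gives no control over the finite field of definition of $Y$
or $Z$.

The paper is organized as follows. Section 1 fixes notation.
In Section 2 we give criteria for large monodromy, and in Section 3 we extend
line bundles from a closed fiber to a family. Section 4 contains the
Noether--Lefschetz Theorem. In Section 5 we reduce the bijectivity of N\'eron's
map to a statement on monodromy, which is proved in Section 6.
Sections 7 and 8 treat elliptic surfaces and the moduli space of curves.
We end with some open problems.

\section{Preliminaries}

Throughout, $k=\overline{\FF}_p$, and varieties are integral and defined over $k$.
Any finite amount of data descends to a finite field $\FF_{q_0}$, which we
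enlarge without comment. The letter $q$ runs through the powers of $q_0$.
The symbols $O$ and $o$ refer to $q\ra\infty$, with all geometric data fixed.
We write $\Fr$ for the geometric Frobenius over $\FF_q$.

Fix a prime $\ell\neq p$ and an isomorphism $\overline{\QQ}_\ell\simeq\CC$.
By a \emph{sheaf} we mean a lisse $\overline{\QQ}_\ell$-Weil sheaf on a smooth
variety $U$. The words irreducible, constant and self-dual refer to the
geometric fundamental group $\pi_1(U)$. The \emph{monodromy group} of a sheaf is
the Zariski closure of the image of $\pi_1(U)$. We use Deligne's theory of
weights \cite{Weil II} freely. In particular, a pure sheaf is a semisimple
representation of $\pi_1(U)$.

Let $\shF$ be irreducible and pure of weight zero, with trace function $t$, and
let $n=\dim(U)$. The trace formula gives
\begin{equation}
\label{orthogonality}
\sum_{z\in U(\FF_q)}|t(z)|^2=(1+o(1))q^n,\qquad
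\sum_{z\in U(\FF_q)}t(z)^2=o(q^n)\quad\text{if $\shF$ is not self-dual}.
\end{equation}

If $\shF$ is pure of weight $w$, then $H^1(U,\shF)$ has weights $\geq w+1$.
We denote its subspace of weight $w+1$ by $H(U,\shF)$.

\begin{lemma}
\label{pure part}
Let $\shF$ be a pure sheaf on a smooth variety $U$ of dimension $n$.
\begin{enumerate}
\item[(i)] The space $H(U,\shF)$ does not change if we shrink $U$.
\item[(ii)] Suppose $U$ is a curve, with smooth completion $j:U\ra\bar{U}$
of genus $g$. Then $H(U,\shF)=H^1(\bar{U},j_*\shF)$, and its dimension is
$$
(2g-2)\rank(\shF)+2h^0(U,\shF)+\sum_{z\in\bar{U}}a_z(\shF),
$$
where $a_z$ is the Artin conductor. A nondegenerate symmetric form on $\shF$
induces a nondegenerate alternating form on this space, and an alternating form
induces a symmetric one.
\item[(iii)] If $\shF$ has weight zero and trace function $t$, then
$$
q^{1-n}\sum_{z\in U(\FF_q)}t(z)=
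q\Tr(\Fr|H^0(U,\shF))-\Tr(\Fr|H(U,\shF))+O(1).
$$
The error is bounded by the sum of the Betti numbers of $\shF$.
\end{enumerate}
\end{lemma}

\proof
Removing a closed subset of codimension $\geq 2$ does not affect $H^1$.
If we remove a smooth divisor $D$, the restriction map on $H^1$ is injective, and
its cokernel lies in $H^0(D,\shF)(-1)$, which has weight $w+2$. This gives (i).
Assertion (ii) follows from \cite{Weil II}, 1.8.4 and 3.2.3, the
Grothendieck--Ogg--Shafarevich formula, and Poincar\'e duality.

For (iii), note that the dual sheaf has trace function $\bar{t}$. The trace
formula and Poincar\'e duality give
$$
q^{1-n}\sum \bar{t}(z)=\sum_i(-1)^i\Tr(q\Fr^{-1}|H^i(U,\shF)).
$$
An eigenvalue $\lambda$ of weight zero contributes $q\bar{\lambda}$, and one of
weight one contributes $-\bar{\lambda}$. Every other eigenvalue contributes a
number of absolute value at most one. Now take complex conjugates.
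\qed

\medskip
For an abelian scheme $A\ra U$, let
$V(A)=T_\ell(A)\otimes\overline{\QQ}_\ell$. This sheaf is pure of weight $-1$.

\begin{lemma}
\label{Kummer}
Let $A$ be an abelian scheme over a smooth variety $U$. Then $A(U)=A(k(U))$, and
this group is an extension of a finitely generated group by a divisible torsion
group. The Kummer map $\kappa:A(U)\ra H^1(U,V(A))$ has torsion kernel, and its
image lies in $H(U,V(A))$.
\end{lemma}

\proof
The first assertion is Weil's extension theorem. The second is the Lang--N\'eron
Theorem \cite{Conrad}, because the $k$-points of an abelian variety over $k$ form
a divisible torsion group. If $\kappa(\alpha)=0$, then a nonzero multiple of
$\alpha$ is infinitely $\ell$-divisible, so $\alpha$ is torsion. Each Kummer class is
fixed by a power of Frobenius, hence has weight zero.
\qed

\medskip
Similarly, a numerically trivial line bundle on a projective variety $Y$ over $k$
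has finite order. So for smooth $Y$, the group $\Pic(Y)_\QQ=\Pic(Y)\otimes\QQ$
embeds into both $\ell$-adic and crystalline cohomology.

\section{Moments and monodromy}

Let $\shV$ be a sheaf on a smooth variety $P$, with monodromy group $G$.
We call $\shV$ \emph{mobile} if the identity component $G^0$ contains an element
without the eigenvalue $1$. A sheaf of rank $N\geq 2$ is mobile if $G$ contains
$\SL_N$, or $\Sp_N$, or $\SO_N$ with $N$ even. Every element of $\SO_N$ with $N$
odd has the eigenvalue $1$, and this is the source of all parity problems below.

Since $G^0$ is irreducible, a direct sum of mobile sheaves is mobile.
Pulling back along a dominant morphism does not change $G^0$, hence preserves
mobility. A mobile sheaf has no nonzero global section.

We call a point $x\in P(k)$ \emph{nonresonant} for $\shV$ if no Frobenius
eigenvalue on $\shV_x$ is a root of unity. The following is our substitute for
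Hilbert's Irreducibility Theorem:

\begin{lemma}
\label{Chebotarev}
Suppose $\shV$ is mobile, and comes from a continuous representation of the
arithmetic fundamental group over a finite extension $E$ of $\QQ_\ell$.
Then the nonresonant points are dense in $P$.
\end{lemma}

\proof
The roots of unity of degree at most $\rank(\shV)$ over $E$ are killed by
some integer $m>0$. The $m$-th power map on $G^0$ is dominant, so the function
$\gamma\mapsto\det(\gamma^m-1)$ does not vanish identically on $G^0$.
Hence the subset of the arithmetic fundamental group on which it is nonzero is
nonempty. This subset is open and stable under conjugation.
By Chebotarev's Theorem, every dense open subset of $P$ contains a closed point
whose Frobenius lies in it.
\qed

\medskip
To prove mobility we shall write traces as sums of almost independent random
variables. The next result is a form of Katz's method of moments
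\cite{Katz 2005}. Let $P$ be an affine space. We give $P(\FF_q)$ the uniform
probability measure and write $\EE$ for the expectation.

\begin{proposition}
\label{moments}
Let $\shV$ be a sheaf of rank $N\geq 8$ on a dense open subset $P^0\subset P$,
pure of weight $w>0$, with monodromy group $G$. Suppose that for each $q$ there
is a finite family of functions $\xi_i:P(\FF_q)\ra\CC$ with the following
properties:
\begin{enumerate}
\item[(a)] The $\xi_i$ have mean zero, they are bounded independently of $i$ and
$q$, and any eight of them are independent.
\item[(b)] We have $\sum\EE|\xi_i|^2=(1+o(1))q^w$.
\item[(c)] We have $\Tr(\Fr|\shV_x)=\pm\sum\xi_i(x)+o(q^{w/2})$, uniformly for
$x\in P^0(\FF_q)$.
\end{enumerate}
Then $\shV$ is irreducible. If $G$ preserves a nondegenerate symmetric or
alternating form, then $G$ contains $\SO_N$ or $\Sp_N$, respectively.
If $\sum\EE(\xi_i^2)=o(q^w)$, then $G$ contains $\SL_N$.
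\end{proposition}

\proof
Set $S=\sum\xi_i$. Clearly $\EE|S|^2=(1+o(1))q^w$. Expand
$\EE|S|^8=\EE(S^4\bar{S}^4)$, and sort the terms by the partition of the eight
factors according to equal indices. By (a), a partition with a block of size one
contributes zero. For $2\leq b\leq 8$ we have $\sum\EE|\xi_i|^b=O(q^w)$, so the
other partitions with at most three blocks contribute $O(q^{3w})$.
There remain the $105$ partitions into pairs. Up to an error $O(q^{3w})$, each
contributes a product of four factors, where each factor is $\sum\EE|\xi_i|^2$,
or $\sum\EE(\xi_i^2)$, or the conjugate of the latter. For exactly $24$ of them,
all factors are of the first kind. Consequently
$$
\limsup q^{-4w}\,\EE|S|^8\leq 105,
$$
and the bound improves to $24$ if $\sum\EE(\xi_i^2)=o(q^w)$.

The group $G^0$ is reductive because $\shV$ is pure. Let
$M_{2j}=\dim\End_G(\shV^{\otimes j})$. By the trace formula, the average of
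$q^{-wj}|\Tr(\Fr|\shV_x)|^{2j}$ over $P^0(\FF_q)$ differs by $o(1)$ from the trace of
$\Fr$ on the coinvariants of $(\shV\otimes\shV^\vee)^{\otimes j}$.
The eigenvalues on this space have absolute value one, so they approach $1$
simultaneously along some sequence of $q$. Hence the upper limit of the
averages is $M_{2j}$. Since $P^0(\FF_q)$ has measure $1-o(1)$, condition (c)
yields $M_2\leq 1$ and $M_8\leq 105$, and $M_8\leq 24$ in the last case.
In particular $\shV$ is irreducible.

For $N\geq 8$, the groups $\operatorname{O}_N$, $\Sp_N$ and $\GL_N$ have eighth
moments $105$, $105$ and $24$. By Guralnick and Tiep (\cite{GT}, Theorem 1.4),
a closed subgroup of one of these groups with reductive identity component and
the same eighth moment contains the derived group, provided $N>6$.
\qed

\section{Extending line bundles}

Let $f:\shY\ra P$ be a smooth projective morphism with connected fibers $Y_x$,
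where $P$ is a smooth affine variety. Let $e$ be a relative algebraic
self-correspondence of degree zero with rational coefficients. We assume that $e$ is
idempotent on the second $\ell$-adic and the second crystalline cohomology of
every closed fiber. Set
$$
\shH=eR^2f_*\overline{\QQ}_\ell(1),
$$
and let $\shH_0\subset\shH$ be the largest constant subsheaf.

\begin{proposition}
\label{extension}
Suppose $x\in P(k)$ is nonresonant for $\shH/\shH_0$. Then every
$L\in\Pic(Y_x)_\QQ$ with $eL=L$ is the restriction of an element of
$\Pic(\shY)_\QQ$.
\end{proposition}

\proof
We follow the strategy of \cite{Ambrosi}. We may assume that $x$ and $L$ are
defined over $\FF_{q_0}$. Morrow's variational Tate theorem
(\cite{Morrow}, Theorem 1.4) says that the crystalline class $c_1(L)$ comes from
$\Pic(\shY)_\QQ$ if it extends to a horizontal section of
$R^2f_{\mathrm{crys}*}\O\otimes\QQ$. Since $c_1$ is injective on $\Pic(Y_x)_\QQ$,
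it suffices to find such a section.

The $F$-isocrystal $R^2f_{\mathrm{crys}*}\O\otimes\QQ$ is overconvergent
\cite{Ambrosi}. By Kedlaya's full faithfulness theorem \cite{Kedlaya 2004},
the idempotent $e$ acts on it as an overconvergent $F$-isocrystal.
Let $\shE$ be its image, twisted by one, and let $\shE_0\subset\shE_x$ be the
space of values of horizontal sections. The trace of an algebraic correspondence
on $H^2$ of a smooth projective variety over a finite field is the same in
$\ell$-adic and crystalline cohomology (\cite{KM}, Theorem 2). Hence $\shH$ and
$\shE$ have the same Frobenius eigenvalues at all closed points.
So both are pure of weight zero, and their duals have the same $L$-function.

In both theories we have the trace formula, Poincar\'e duality, and the
fact that $H^i_c$ of an object of weight zero has weights $\leq i$
(see \cite{EL}, \cite{Kedlaya 2006a}, \cite{Kedlaya 2006b} for isocrystals).
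Set $m=\dim(P)$. The zeros and poles of weight $2m$ of the $L$-function come from
$H^{2m}_c$ alone, and this group is dual to $H^0(m)$. It follows that Frobenius
has the same eigenvalues on $\shH_0$ and on $\shE_0$. The same then holds for
$(\shH/\shH_0)_x$ and $\shE_x/\shE_0$. Thus Frobenius has no nonzero fixed vector in
$\shE_x/\shE_0$. It fixes $c_1(L)\in\shE_x$, and we conclude $c_1(L)\in\shE_0$.
\qed

\begin{theorem}
\label{Picard numbers}
Suppose that the quotient of $R^2f_*\overline{\QQ}_\ell$ by its largest constant
subsheaf is mobile. Then the points $x\in P(k)$ for which
$\Pic(\shY)_\QQ\ra\Pic(Y_x)_\QQ$ is surjective are dense in $P$.
\end{theorem}

\proof
Apply Lemma \ref{Chebotarev}, and Proposition \ref{extension} with $e=1$.
\qed

\section{The Noether--Lefschetz Theorem}

Let $X$ be a smooth projective threefold over $k$, and $H$ an ample divisor.
For large $d$, set $\delta(d)=b_2(Y)-b_2(X)$, where $Y\in|dH|$ is any smooth
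member. By a \emph{node} we mean a double point whose projective tangent cone is
a smooth conic. Here is our first main result:

\begin{theorem}
\label{NL}
Fix a point $z_0\in X(k)$. For all sufficiently large $d$, the following holds:
\begin{enumerate}
\item[(i)] If $\delta(d)$ is even, then the smooth surfaces $Y$ for which
$\Pic(X)\ra\Pic(Y)$ is bijective are dense in $|dH|$.
\item[(ii)] If $\delta(d)$ is odd, then the surfaces $Y$ with a node at $z_0$
and no other singularity for which $\Pic(X)\ra\Pic(Y)$ is bijective are dense
among the members of $|dH|$ that are singular at $z_0$.
\end{enumerate}
\end{theorem}

\proof
In case (i), set $X'=U=X$ and $L=dH$. In case (ii), let $X'\ra X$ be the blowing up
of $z_0$, with exceptional plane $E$, and set $U=X-\{z_0\}$ and $L=dH-2E$.
Let $P=H^0(X',\O(L))$. For large $d$ the divisor $L$ is very ample, and the
sections in $P$ take arbitrary values at any eight points of $U$.
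In case (ii) they also cut out all conics on $E$. Choose a dense affine open
subset $P^0\subset P$ over which the zero schemes $Y'_x\subset X'$ are smooth
and, in case (ii), meet $E$ in a smooth conic.

By the weak Lefschetz Theorem, the Gysin map $H^i(Y'_x)\ra H^{i+2}(X')(1)$ is
bijective for $i=3,4$ and surjective for $i=2$. The kernels for $i=2$ form a
sheaf $\shV$ on $P^0$, pure of weight two and of rank $N=b_2(Y'_x)-b_2(X')$.
We claim that $N$ is even. In case (i) this is the hypothesis. The Euler
number of $Y'_x$ is
$$
c_2(X')\cdot L+K_{X'}\cdot L^2+L^3.
$$
In case (ii) we have $K_{X'}=K_X+2E$ and $E^3=1$, and $c_2(X')$ is the pullback of
$c_2(X)$. So the Euler number is that of a smooth member of $|dH|$. The first
Betti numbers agree as well, whereas $b_2(X')=b_2(X)+1$. Hence $N=\delta(d)-1$
is even. The formula also shows that $N\geq 8$ for large $d$.

For $z\in U(\FF_q)$, let $\xi_z(x)$ be $1-1/q$ if the section $x$ vanishes at $z$,
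and $-1/q$ otherwise. These functions satisfy conditions (a) and (b) of
Proposition \ref{moments} with $w=2$. Comparing the trace formulas for $Y'_x$ and
$X'$ by means of the Gysin maps, we get
$$
\Tr(\Fr|\shV_x)=\#Y'_x(\FF_q)-q^{-1}\#X'(\FF_q)+O(q^{1/2})
=\sum_z\xi_z(x)+O(q^{1/2}).
$$
In case (ii), the second equality holds because the conic has $q+1$ points and $E$
has $q^2+q+1$ points. Thus (c) holds, and $\shV$ is irreducible.
By semisimplicity, the sheaf with stalks $H^2(Y'_x)$ is the direct sum of $\shV$ and
a constant sheaf. The two summands are orthogonal, so the intersection form is
nondegenerate on $\shV$. Therefore the monodromy group of $\shV$ contains
$\SO_N$, and $\shV$ is mobile.

The total space $\shY$ of the family is an open subset of a vector bundle over
$X'$, so $\Pic(X')\ra\Pic(\shY)$ is surjective. By Theorem \ref{Picard numbers},
the map $\Pic(X')_\QQ\ra\Pic(Y'_x)_\QQ$ is surjective for a dense set of $x$.
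It is injective by the weak Lefschetz Theorem. Let $Y\subset X$ be the image of such
a surface $Y'_x$. In case (ii), the group $\Pic(Y)$ embeds into $\Pic(Y'_x)$, and
its elements have degree zero on the conic, on which $E$ has nonzero degree.
So in both cases $\Pic(X)_\QQ\ra\Pic(Y)_\QQ$ is bijective.

It remains to deal with torsion. We use the Lefschetz Theorem for flat cohomology
of Cotner and Zavyalov (\cite{CZ}, Theorem 1.1.1): If $d$ is large, then for
every divisor $Y\in|dH|$ and every $m>0$, the map
$H^i(X,\mu_m)\ra H^i(Y,\mu_m)$ is bijective for $i=1$ and injective for $i=2$.
By the Kummer sequence, $\Pic(X)\ra\Pic(Y)$ is bijective on torsion subgroups,
and it is injective modulo $m$. In particular it is injective.
Given $M\in\Pic(Y)$, write $mM=M'|_Y$ with $m>0$ and $M'\in\Pic(X)$.
Then $M'=mM''$ for some $M''\in\Pic(X)$. The difference $M-M''|_Y$ is torsion,
hence comes from $X$, and so does $M$.
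\qed

\begin{remark}
The eigenvalues of Frobenius on $H^2(1)$ that are not roots of unity occur in
pairs $\lambda,\lambda^{-1}$. So the Tate Conjecture implies $\rho\equiv b_2$
modulo two for smooth projective varieties over $k$. Granting it,
no smooth member of $|dH|$ has the Picard number of $X$ if $\delta(d)$ is odd.
\end{remark}

\section{Mordell--Weil groups of linear sections}

Let $U$ be a smooth affine variety of dimension $n\geq 2$. Let $\Lambda$ be a
finite-dimensional space of sections of a line bundle that defines a locally
closed embedding of $U$ into projective space. Set $P=\Lambda^{n-1}$.
For $x\in P$, let $Z_x\subset U$ be the common zero scheme of the $n-1$ sections.
The total space $\shZ\subset U\times P$ of this family is a vector bundle over $U$.
Let $\bar{\eta}$ be a geometric generic point of $P$. A statement holds for
\emph{general} $x$ if it holds for all $k$-points of a dense open subset of $P$.

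By Bertini's Theorem (\cite{Jouanolou}, Theorem 6.10), the preimage of
$Z_{\bar{\eta}}$ in any connected finite \'etale covering of a dense open subset of
$U$ is a smooth connected curve. In particular,
$\pi_1(Z_{\bar{\eta}})\ra\pi_1(U)$ is surjective.

Let $\shF$ be a pure sheaf on $U$. By generic base change, there is a dense open
subset $P^0\subset P$ over which the $Z_x$ are smooth connected curves and the
groups $H^i(Z_x,\shF)$ are the stalks of sheaves. The map
$H^i(U,\shF)\ra H^i(Z_x,\shF)$ is bijective for $i=0$ and injective for $i=1$,
because this holds at $\bar{\eta}$. We obtain pure sheaves $\shI(\shF)$ and
$\shV(\shF)$ on $P^0$ with stalks
$$
\shI(\shF)_x=H(Z_x,\shF),\qquad \shV(\shF)_x=H(Z_x,\shF)/H(U,\shF).
$$
The sheaf $\shI(\shF)$ is also the image of $H^1_c$ in $H^1$, so we may compute
its rank from Lemma \ref{pure part} (ii) on any geometric fiber.
Up to shrinking $P^0$, neither sheaf changes if we shrink $U$.
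Suppose $\shF$ has weight zero and trace function $t$. Applying
Lemma \ref{pure part} (iii) to $U$ and to $Z_x$, we get
\begin{equation}
\label{trace}
-\Tr(\Fr|\shV(\shF)_x)=
\sum_{z\in Z_x(\FF_q)}t(z)-q^{1-n}\sum_{z\in U(\FF_q)}t(z)+O(1),
\end{equation}
uniformly for $x\in P^0(\FF_q)$.

Now let $A\ra U$ be an abelian scheme, and write $V=V(A)$.
The aim of this section is the following criterion:

\begin{proposition}
\label{criterion}
If $\shV(V)$ is mobile, then the points $x\in P(k)$ for which $A(U)\ra A(Z_x)$ is
bijective are dense in $P$.
\end{proposition}

We first treat the kernel and the torsion in the cokernel, for which mobility is
not needed. The idea of restricting division points is N\'eron's
(compare \cite{Roessler}, Appendix B).

\begin{lemma}
\label{finite}
Let $T\ra U$ be finite and flat. For general $x$, every section of $T$ over $Z_x$
extends to a section over $U$.
\end{lemma}

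\proof
A section over $Z_x$ factors through an irreducible component $T'\subset T$,
taken with the reduced structure. If $T'$ has degree one over $U$, then it is a
section, because $U$ is normal. We check that the other components have no section
over a general $Z_x$. Suppose the separable degree of $T'$ is larger than one.
Over a dense open subset of $U$, the scheme $T'$ then maps to a connected \'etale
covering of degree larger than one, and this covering stays connected on a
general $Z_x$. Suppose $T'$ is purely inseparable of degree larger than one.
Then $k(T')$ contains a $p$-th root of some $\varphi\in k(U)$ with $d\varphi\neq 0$.
A general $Z_x$ has general tangent direction at a general point. So $d\varphi$
does not vanish on it, and $\varphi$ is not a $p$-th power in $k(Z_x)$.
\qed

\begin{lemma}
\label{saturation}
For general $x$, the map $A(U)\ra A(Z_x)$ is injective and its cokernel is torsion
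free.
\end{lemma}

\proof
The kernel is torsion by Lemma \ref{Kummer}, because restriction is injective on
$H^1(U,V)$. A section of prime order $r\neq p$ vanishes nowhere. There are only
finitely many sections of order $p$, and none of them vanishes on a general $Z_x$.
This proves injectivity.

For $\alpha\in A(U)$ and a prime $r$, let $T_{\alpha,r}\ra U$ be the
finite flat scheme of solutions of $r\beta=\alpha$. We have to show that the
conclusion of Lemma \ref{finite} holds for all $T_{\alpha,r}$ on one dense open
subset of $P$. For $r=p$ there are only finitely many isomorphism classes of
such schemes, because $A(U)/pA(U)$ is finite. So let $r\neq p$.

Choose a connected finite \'etale covering $U_1\ra U$ over which $A[m]$ is
constant, for some $m\geq 3$ prime to $p$. By Raynaud's criterion
(\cite{SGA 7}, Expos\'e IX, 4.7), the pullback of $A$ to any discretely valued field
over $U_1$ has semistable reduction. Hence wild inertia acts trivially on $A[r]$.
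It therefore acts on $T_{\alpha,r}$ by translations of order dividing $r$,
that is, trivially. So $T_{\alpha,r}\times_UU_1$ is tame at every such valuation.

After a dominant generically finite base change $P'\ra P$ with $P'$ smooth,
the family of curves $\shZ\times_UU_1$ has a smooth proper compactification with
\'etale boundary. Note that $P'$ does not depend on $\alpha$ or $r$.
For a tame covering of such a family, the number of connected components of the
geometric fibers is constant (\cite{SGA 1}, Expos\'e XIII, 2.9 and 2.10).
Each connected component of $T_{\alpha,r}\times_UU_1$ stays connected on
$Z_{\bar{\eta}}$, hence on $Z_x$ for all $x$ in the image of $P'$.
The same follows for the connected components of $T_{\alpha,r}$.
So a section over such a curve $Z_x$ lies in a component of degree one.
\qed

\medskip
\emph{Proof of Proposition \ref{criterion}:}
By Lemma \ref{saturation}, it suffices to find a dense set of $x$ for which
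the cokernel is torsion. To apply Proposition \ref{extension}, we convert
sections into line bundles on surfaces.

Every abelian variety over an infinite field is a quotient of a Jacobian.
Shrinking $U$, we therefore find a smooth proper curve $\shC\ra U$ with connected
fibers and Jacobian $J$, and homomorphisms $\iota:A\ra J$ and $\pi:J\ra A$ such that
$\pi\iota$ is multiplication by an integer $m>0$. Replacing $\iota$ by a multiple,
we may assume that $\iota\pi$ is induced by a divisor $\Gamma$ on $\shC\times_U\shC$.

The surface $\shC\times_UZ_{\bar{\eta}}$ has a smooth projective compactification
that is fibered over the completion of $Z_{\bar{\eta}}$. We spread it out.
This gives a dominant generically finite morphism $P'\ra P^0$ from a smooth
affine variety, and a smooth projective family of surfaces $f:\shY\ra P'$.
The family contains $\shY^0=\shC\times_U\shZ'$ as an open subset, where
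$\shZ'=\shZ\times_PP'$. We may assume that the components of $\shY-\shY^0$ are
relative curves with irreducible geometric fibers, and that the closure of $\Gamma$
is a relative correspondence of degree zero on $\shY$.

The characteristic polynomial of $\Gamma$ on $H^2$ of a closed fiber has
rational coefficients. It depends neither on the fiber nor on the cohomology
theory (\cite{KM}, Theorem 2). So there is a polynomial $\phi$ over $\QQ$
with $\phi(m)=1$ such that $e=\phi(\Gamma)$ projects onto the generalized
eigenspace for the eigenvalue $m$, in both theories.
Let $\shH_0\subset\shH$ be the sheaves attached to $e$ in Section 3.

Let $Y$ be the fiber at a closed point $x'\in P'$ with image $x\in P$, and
$Y^0=Y\cap\shY^0$. The kernel of $H^2(Y)(1)\ra H^2(Y^0)(1)$ is spanned by the
components of $Y-Y^0$, and the image is the part of weight zero.
Since $Z_x$ is affine, the Leray spectral sequence gives an exact sequence
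$$
0\lra H^1(Z_x,V(J))\lra H^2(Y^0)(1)\lra\overline{\QQ}_\ell.
$$
These maps commute with $\Gamma$, which acts on $V(J)=\iota(V)\oplus\ker(\pi)$
with the eigenvalues $m$ and $0$. Hence $\shH$ has a filtration in which one
subquotient is the pullback of $\shV(V)$ and the others are constant.
Using semisimplicity and mobility, we infer that $\shH/\shH_0$ is the
pullback of $\shV(V)$. By Lemma \ref{Chebotarev}, its nonresonant points $x'$ are
dense in $P'$. Fix such a point.

Let $\alpha\in A(Z_x)$. Then $\iota(\alpha)$ is represented by some
$L\in\Pic(Y)_\QQ$ of degree zero on the fibers of $Y^0\ra Z_x$. It is also represented
by $eL$, because $\phi(m)=1$. By Proposition \ref{extension}, a multiple of $eL$
extends to a line bundle on $\shY$. This line bundle defines a section of $J$
over $\shZ'$. Applying $\pi$, we obtain a section $\beta'\in A(\shZ')$ whose
restriction to the fiber over $x'$ is $a\alpha$, for some integer $a>0$.

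It remains to descend from $\shZ'$ to $U$. The Kummer classes of $\beta'$ on the
fibers form a global section of $\shI(V)$ over $P'$. Its image in the mobile sheaf
$\shV(V)$ is zero. So it is the constant section given by a class $c\in H(U,V)$.
Let $\beta\in A(k(\shZ))$ be the trace of $\beta'$ along the extension
$k(\shZ)\subset k(\shZ')$, and let $b$ be the degree of this extension.
The field $k(\shZ)$ is purely transcendental over $k(U)$, so in fact $\beta\in A(U)$.
On $Z_{\bar{\eta}}$, the section $\beta$ is a sum of $b$ conjugates of $\beta'$,
counted with multiplicity, and each of them has Kummer class $c$.
Hence $\kappa(\beta)=bc$. Consequently $\beta|_{Z_x}-ab\alpha$ has trivial Kummer
class. It is torsion by Lemma \ref{Kummer}, so a nonzero multiple of $\alpha$ comes from
$A(U)$.
\qed

\section{Correcting the parity}

Let $A$ be an abelian scheme over a smooth variety $S$ of dimension $n\geq 2$, and
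set $K=k(S)$. After enlarging $q_0$, we may write
$$
V(A)=\bigoplus_i\shF_i\otimes W_i.
$$
Here the $\shF_i$ are pairwise nonisomorphic irreducible sheaves, pure of
weight zero, and the $W_i$ are constant. Let $\shF_1,\ldots,\shF_r$ be those
that carry a nondegenerate alternating form. They define a vector
$$
h(A)=(\dim H(S,\shF_i))_{1\leq i\leq r}\in(\ZZ/2\ZZ)^r.
$$

By a \emph{semistable place} we mean a divisorial valuation $v$ of a finite Galois
extension of $K$ at which $A$ has semistable reduction. The inertia group at $v$
then acts unipotently, through its quotient $\ZZ_\ell(1)$. Let $\tau_i(v)$ be the
codimension of the inertia invariants in $\shF_i$, and
$$
\tau(v)=(\tau_i(v))_{1\leq i\leq r}\in(\ZZ/2\ZZ)^r.
$$
We call $A$ \emph{unobstructed} if $h(A)$ lies in the subgroup generated by the
$\tau(v)$. If $V(A)$ is irreducible, then $r=1$, and $\tau_1(v)$ is the toric rank
of the reduction at $v$.

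We can now state the second main result:

\begin{theorem}
\label{Neron}
Let $A$ be an unobstructed abelian scheme over a smooth variety $S$ of dimension
at least two over $k$. Then the integral curves $Z\subset S$ for which
the specialization map
$$
A(k(S))\lra A(k(Z))
$$
is bijective have dense union in $S$. This applies if $V(A)$ is irreducible and some
semistable place has odd toric rank. In particular, it applies to every elliptic
curve with nonconstant $j$-invariant.
\end{theorem}

First we show that valuations of $K$ itself suffice:

\begin{lemma}
\label{split}
For every semistable place $v'$ there is a divisorial valuation $v$ of $K$ at which
$A$ has semistable reduction and $\tau(v)=\tau(v')$.
\end{lemma}

\proof
Let $K'$ be the Galois extension on which $v'$ is defined. Choose a normal
projective model of $K'$ on which the Galois group acts and $v'$ is given by a
prime divisor $D$. Let $z\in D$ be a general closed point. By Abhyankar's Lemma,
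the local fundamental group of the complement of $D$ at $z$ acts on $V(A)$ through
the same unipotent action of $\ZZ_\ell(1)$ as the inertia group of $v'$.

Choose an integral curve $R$ through $z$ that is smooth and transversal to $D$
at $z$, and that is not stable under any nontrivial $\sigma$ in the Galois group.
A general complete intersection of large degree through $z$ and one point of a
free orbit will do. Take local coordinates $u,y_2,\ldots,y_n$ at $z$ with
$D=\{u=0\}$ and $R=\{y_2=\ldots=y_n=0\}$. Let $v_m$ be the monomial valuation with
$v_m(u)=1$ and $v_m(y_i)=m$. It is divisorial. Since $v_m(u)=1$, its inertia group
has the same image on $V(A)$ as that of $v'$.

We claim that no $\sigma\neq 1$ fixes $v_m$ if $m$ is large. This is clear if
$\sigma$ moves $z$. Otherwise there is a function $\varphi$, regular at $z$, such that
$\varphi$ vanishes on $R$ but $\sigma(\varphi)$ does not. Then $v_m(\varphi)\geq m$,
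whereas $v_m(\sigma(\varphi))$ is at most the order of $\sigma(\varphi)|_R$ at $z$.
This proves the claim. For large $m$, the fields $K$ and $K'$ thus have the same
completion at $v_m$, and we take $v=v_m|_K$.
\qed

\begin{proposition}
\label{mobile}
If $A$ is unobstructed, then there are a dense affine open subset $U\subset S$ and a
linear system $\Lambda$ on $U$ as in Section 5 such that $\shV(V(A))$ is mobile.
\end{proposition}

\proof
By Lemma \ref{split}, there are distinct semistable places $v_1,\ldots,v_s$ of $K$
with $h(A)=\sum\tau(v_j)$. Choose a normal projective model $\bar{S}$ of $K$ on which
they are given by prime divisors $D_1,\ldots,D_s$, and a very ample line bundle $\O(1)$.
Let $U$ be a dense affine open subset common to $S$ and $\bar{S}$, disjoint from the
$D_j$. Its complement $D\subset\bar{S}$ is a divisor.

Choose a general closed point $z_j\in D_j$ and a subscheme $T_j\subset D_j$ of length
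two supported at $z_j$. Let $T=\bigcup T_j$, and let $\Lambda$ be the space of
sections of $\O(d)$ that vanish on $T$. We take $d$ even and large. Then $\Lambda$
embeds $\bar{S}-T$, generates the ideal of $T$, and takes arbitrary values
at any eight points of $U$. We shall prove that $\shV(\shF)$ is mobile for each
irreducible summand $\shF=\shF_i$. This suffices, because $\shV(V(A))$ is
geometrically a direct sum of such sheaves.

Let $\bar{Z}\subset\bar{S}_{\bar{\eta}}$ be the geometric generic complete intersection
of $n-1$ members of $\Lambda$. It is a smooth curve, and it avoids the singular loci
of $\bar{S}$ and $D$. Near $z_j$ its intersection with $D$ is $T_j$, and all its
other intersections with $D$ are transversal. By adjunction, the genus of $\bar{Z}$
tends to infinity with $d$. The space $H(U,\shF)$ does not depend on $d$.
By Lemma \ref{pure part}, we may therefore assume that $\shV(\shF)$ has rank $N\geq 8$.

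Let $t$ be the trace function of $\shF$. For $z\in U(\FF_q)$, set
$$
\xi_z(x)=t(z)\bigl(\mathbf{1}_{z\in Z_x}-q^{1-n}\bigr).
$$
These functions satisfy condition (a) of Proposition \ref{moments}.
Conditions (b) and (c), with $w=1$, follow from (\ref{orthogonality}) and
(\ref{trace}). So $\shV(\shF)$ is irreducible. If $\shF$ is not self-dual, then
$\sum\EE(\xi_z^2)=o(q)$ by (\ref{orthogonality}), and the monodromy group
contains $\SL_N$.

Suppose $\shF$ is self-dual. The sheaf $\shI(\shF)$ is the direct sum of
$\shV(\shF)$ and a constant sheaf. Hence the form from Lemma \ref{pure part} (ii)
is nondegenerate on $\shV(\shF)$. If the form on $\shF$ is symmetric, the
monodromy group contains $\Sp_N$. Otherwise we have $\shF=\shF_i$ with $i\leq r$,
and the monodromy group contains $\SO_N$. It remains to check that $N$ is even in
this case. Since $\shF_i$ has even rank, we have
$$
N\equiv\sum_{z\in\bar{Z}}a_z(\shF_i)-\dim H(S,\shF_i)\pmod 2.
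$$

Let $D'$ be an irreducible component of $D$. The scheme $\bar{Z}\cap D'$ has length
$d^{n-1}\deg(D')$, which is even. So it has an even number of points outside $T$.
These points form the geometric generic fiber over $P$ of a vector bundle over the
irreducible variety $D'-T$. They are therefore permuted transitively by the
automorphisms of $\bar{\eta}$ over $P$. Such automorphisms commute with the map
$Z_{\bar{\eta}}\ra U$, so $\shF_i$ has the same conductor at all these points, even if
its ramification is wild. Their total contribution is even.

At $z_j$, the curve $\bar{Z}$ meets $D_j$ with multiplicity two. So a generator of
the tame inertia group acts as the square of a unipotent generator at $v_j$, and
the conductor is $\tau_i(v_j)$. We conclude
$N\equiv\sum_j\tau_i(v_j)-\dim H(S,\shF_i)\equiv 0$.
\qed

\medskip
\emph{Proof of Theorem \ref{Neron}:}
By Propositions \ref{mobile} and \ref{criterion}, specialization to $Z_x$ is
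bijective for a dense set of $x\in P(k)$. The union of these curves is dense in
the irreducible variety $\shZ$, hence their images have dense union in $S$.

If $V(A)$ is irreducible and some $\tau(v)$ is nonzero, then $\tau(v)$ generates
$\ZZ/2\ZZ$, so $A$ is unobstructed. An elliptic curve with nonconstant
$j$-invariant has a semistable place of toric rank one over any pole of $j$.
Its sheaf $V(A)$ is semisimple of rank two, and the monodromy contains a
nontrivial unipotent element. Hence $V(A)$ is irreducible.
\qed

\begin{remark}
\label{necessary}
If the Birch--Swinnerton-Dyer Conjecture holds, then the parity condition cannot be
dropped, even for irreducible $V(A)$. To see this, let $A\ra B$ be an abelian scheme
over a smooth proper curve with $V(A)$ irreducible. One may take for $B$ a general
complete intersection curve in the Satake compactification of a moduli space of
abelian surfaces with level structure. Then $\End(A)=\ZZ$. So the Mordell--Weil ranks
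of the pullbacks of $A$ to $B\times\PP^1$ and to the total space of $A$ differ by one.
Let $S$ be the one with odd rank. On any curve $Z\subset S$ all conductors vanish,
so the space in Lemma \ref{pure part} (ii) has even dimension. The conjecture then
predicts that $A(k(Z))$ has even rank.
\end{remark}

\section{Application to elliptic surfaces}

Let $C$ be a smooth proper curve over $k$, with function field $F$, and let $E$
be an elliptic curve over the rational function field $F(T)$.
For all but finitely many $t\in F$ we have an elliptic curve $E_t$ over $F$.
If $E$ is not isotrivial, Theorem \ref{Neron} gives closed points of $\PP^1_F$ at which
the Mordell--Weil group does not jump. Here we show that rational points usually
suffice.

\begin{theorem}
\label{elliptic}
Suppose that $p\geq 5$, and that the $j$-invariant of $E$ has a pole at a closed point
of $\PP^1_F$ whose residue field is separable over $F$. Then the specialization map
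$E(F(T))\ra E_t(F)$ is bijective for infinitely many $t\in F$.
\end{theorem}

\proof
Let $D\subset C\times\PP^1$ be a reduced divisor outside of which $E$ extends to an
elliptic curve, and let $D_1\subset D$ be the closure of the given pole.
Choose a point $z_0\in D_1$ at which $D$ is \'etale over $C$, and let $c_0\in C$ be
its image. Let $U$ be the complement of $D$, of the section $T=\infty$, and of the
fiber over $c_0$.

Let $L$ be a line bundle on $C$ of large degree. We view a pair
$x=(a,b)\in\Lambda_0=H^0(C,L)^2$ as a section of $L\boxtimes\O(1)$.
For general $x$, its zero scheme $\bar{Z}_x$ is the graph of $a/b:C\ra\PP^1$.
Let $\Lambda_1\subset\Lambda_0$ be the subspace of sections whose restriction to $D_1$
vanishes to order at least two at $z_0$. It contains $H^0(C,L(-2c_0))^2$, so both
systems embed $U$. The tangent line of $D_1$ at $z_0$ is not vertical. Hence a general
member of $\Lambda_1$ is again a graph, and it meets $D_1$ at $z_0$ with multiplicity
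two. Apart from this, the general members of both systems meet $D$ transversally
at smooth points. By Proposition \ref{criterion}, it suffices to show that
$\shV(V(E))$ is mobile for one of the two systems.

Let $\shF$ be a twist of $V(E)$ of weight zero. As before, it is irreducible, and it
carries an alternating form. It is tamely ramified because $p\geq 5$. So the conductor
at a transversal intersection with a component $D'$ of $D$ is a number $a(D')$ that
depends only on $D'$. Along $D_1$, a generator of inertia acts by a nontrivial
unipotent element or its negative. Thus $a(D_1)>0$, and the conductor at the
tangency is $1$. Passing from $\Lambda_0$ to $\Lambda_1$ therefore changes the sum of the
conductors by the odd number $1-2a(D_1)$. By Lemma \ref{pure part}, the rank $N$ of
$\shV(\shF)$ is even for one of the two systems. Let $P$ be this system.
The intersection number $\bar{Z}_x\cdot D_1$ tends to infinity with $\deg(L)$, so we may
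assume $N\geq 8$.

Let $\theta$ be the trace function of $\shF$, extended by zero to $C\times\PP^1$.
For $c\in C(\FF_q)$ with $c\neq c_0$, set $\theta_c(x)=\theta(c,a(c):b(c))$, with the
value zero if $a(c)=b(c)=0$. The pairs $(a(c),b(c))$ are uniformly distributed, and
any eight of them are independent. The mean of $\theta_c$ is
$$
\mu_c=\frac{q-1}{q^2}\sum_{y\in\PP^1(\FF_q)}\theta(c,y).
$$
Set $\xi_c=\theta_c-\mu_c$. These functions satisfy condition (a) of
Proposition \ref{moments}. On all but finitely many fibers $\{c\}\times\PP^1$, the
$j$-invariant is nonconstant, so $\shF$ is irreducible there and $\mu_c=O(q^{-1/2})$,
uniformly in $c$. Hence $\sum|\mu_c|^2=O(1)$, and (\ref{orthogonality}) gives condition
(b) with $w=1$. Moreover, $\sum\mu_c=q^{-1}\sum_{z\in U(\FF_q)}\theta(z)+O(1)$, so
(\ref{trace}) gives condition (c). As in the proof of Proposition \ref{mobile}, the
monodromy group of $\shV(\shF)$ contains $\SO_N$, and $\shV(\shF)$ is mobile.
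\qed

\begin{remark}
Conrad, Conrad and Helfgott \cite{CCH} construct nonisotrivial elliptic surfaces over
$\FF_q(u)$ of rank one whose rational fibers all have root number $+1$, also after
extending the constant field. Under the parity conjecture, the rank jumps on every
rational fiber. In their examples the poles of $j$ are inseparable.
\end{remark}

\section{Curves in the moduli space}

We return to the questions in \cite{Schroeer}, Section 11. For a point
$x\in M_{g,n}$ corresponding to a curve without automorphisms, let $C_x$ be the
associated smooth pointed curve over the residue field of $x$.
We write $\Pic(C_x/x)$ for the group of rational points of its Picard scheme.

\begin{theorem}
\label{Franchetta}
Let $k_0$ be any field of characteristic $p>0$, and let $g\geq 3$ and $n\geq 0$.
Then the moduli space $M_{g,n}$ over $k_0$ contains a dense set of points $x$ with
$\dim\overline{\{x\}}=1$ such that $\Pic(C_x/x)$ is freely generated by the canonical
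class and the marked points.
\end{theorem}

\proof
First suppose $k_0=k$. Let $S\subset M_{g,n}$ be the smooth open subset of curves
without automorphisms, and $J\ra S$ the Jacobian of the universal curve.
The sheaf $V(J)$ is irreducible, because its monodromy is the full symplectic group
(\cite{DM}, Section 5). The divisor of irreducible curves with one node yields a
semistable place of toric rank one. So $J$ is unobstructed.
Propositions \ref{mobile} and \ref{criterion} give an open subset $U\subset S$ and
a family of curves $Z\subset U$, with $J(k(S))=J(k(Z))$ for a dense set of members.

By \cite{Schroeer}, Theorem 5.1, the canonical class $K$ and the marked points freely
generate the rational points of the Picard scheme over $k(S)$.
If $n\geq 1$, then over any field this group is the direct sum of the points of $J$
and the multiples of one marked point. So the assertion holds over $k(Z)$.
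If $n=0$, then $J(k(Z))=0$, and the degree embeds the group in question into $\ZZ$.
We have to exclude that $K$ is divisible by a prime factor $r$ of $2g-2$.
The solutions of $rL=K$ form a finite flat $U$-scheme $T_r$ without section.
By Lemma \ref{finite}, it has no section over a general $Z$ either.

Now let $k_0$ be arbitrary, with algebraic closure $\Omega\supset k$, and take $Z$ as
above. A point of $J$ over $\Omega(Z)$ is given by a rational map
$W\otimes k(Z)\dashrightarrow J_{k(Z)}$ for some $k$-variety $W$.
This map factors through the Albanese variety of $W$. We have
$H^0(Z,V(J))=H^0(U,V(J))=0$, so no constant abelian variety maps nontrivially to
$J_{k(Z)}$. Hence the map is constant, and $J(\Omega(Z))=J(k(Z))$.
The schemes $T_r$ acquire no points over $\Omega(Z)$, because $k(Z)$ is algebraically
closed in this field. Thus the assertion holds over $\Omega(Z)$.

Finally, let $x\in M_{g,n}$ be the image of the generic point of $Z\otimes\Omega$ in the
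moduli space over $k_0$. Its closure is a curve. The group $\Pic(C_x/x)$ contains the
canonical class and the marked points, and it embeds into the corresponding group over
$\Omega(Z)$. So the two groups coincide. The points $x$ obtained in this way are dense.
\qed

\section{Open problems}

Our method leaves the following questions open:

\medskip
(1) The surfaces and curves in Theorems \ref{NL} and \ref{Neron} are defined over
finite fields that we do not control. For an arbitrary threefold or abelian scheme,
can they be found over one fixed finite field, with the curves geometrically
irreducible?

\medskip
(2) Can one construct the extra divisor that the Tate Conjecture predicts on the smooth
members of $|dH|$ when $\delta(d)$ is odd, or the extra point predicted in
Remark \ref{necessary}?

\medskip
(3) Over a number field, the analogue of Theorem \ref{Franchetta} concerns closed
points. Are the closed points $x\in M_{g,n}$ over $\QQ$ at which the canonical class
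and the marked points generate $\Pic(C_x/x)$ dense?

\end{document}
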